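# The annealed Franz–Parisi potential bounds the low-degree MMSE for every prior

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsirkas, Wang and Zadik related the monotonicity of the annealed Franz–Parisi (FP) potential to the low-degree MMSE in Gaussian additive models whose prior has nonnegative cumulants. We remove the cumulant assumption and put no structural assumption in its place. Let $\Lambda_d(\lambda)$ be the squared norm of the degree-$d$ likelihood ratio. For every prior, in every dimension, we prove the low-degree I–MMSE inequality
$$\frac12\int_0^{(1-\epsilon)\lambda}\mathrm{Corr}^{\le D}(s)^2\,ds\le\log\Lambda_d(\lambda)+e^{-D}$$
whenever $d\ge C_\epsilon D\log^2(2D)$ and $\log\Lambda_d(\lambda)\le D$. Thus an increasing FP potential implies low-degree hardness of estimation, with the sharp constant in the signal-to-noise ratio. A matching converse holds for estimators that may reweight the observations. The main tool is a dimension-free positivity theorem: a polynomial that is nonnegative against low-degree squares becomes, after a little Gaussian noise, nonnegative up to a nearly exponentially small error.

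## 1 Introduction

A Gaussian additive model (GAM) with prior $P_0$ on $\mathbb R^N$ and signal-to-noise ratio (SNR) $\lambda$ produces the observation
$$Y=\sqrt\lambda X+Z,\qquad X\sim P_0,\quad Z\sim N(0,I_N),$$
with $X$ and $Z$ independent. We assume only that $P_0$ has finite moments and is not the point mass at $0$.

**Low-degree MMSE.** Following [SW22], set
$$\mathrm{Corr}^{\le D}(\lambda)=\sup_f\frac{\mathbb E\langle f(Y),X\rangle}{\sqrt{\mathbb E|f(Y)|^2}},$$
where $f:\mathbb R^N\to\mathbb R^N$ ranges over nonzero polynomial maps of degree at most $D$. The least mean squared error of such a map is $\mathbb E|X|^2-\mathrm{Corr}^{\le D}(\lambda)^2$. Upper bounds on the correlation are therefore MMSE lower bounds.

**The annealed FP potential.** Let $A=\langle X,X'\rangle$ be the overlap of two independent draws from $P_0$. If $A$ has density $p$, the annealed version of the potential of [FP95] is
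$$\mathcal F_{\mathrm{ann},\lambda}(q)=-\lambda q-\log p(q).$$
The physics prediction is that efficient algorithms get stuck where this function starts to increase. We will also use
$$q(k)=\inf\{y:\mathbb P(|A|>y)\le e^{-k}\},\qquad a_k=(\mathbb E|A|^k)^{1/k},\qquad \Lambda_d(\lambda)=\sum_{k=0}^d\frac{\lambda^k\,\mathbb EA^k}{k!}.$$
Here $\mathbb EA^k=|\mathbb EX^{\otimes k}|^2\ge0$. The quantity $\Lambda_d$ governs degree-$d$ detection [KWB19], and [BEH+22] connects it to the area under $e^{-\mathcal F_{\mathrm{ann},\lambda}}$.

**Obstacles and prior results.** The closest work is [TWZ26]. Assuming that all low-order joint cumulants of $P_0$ are nonnegative, along with regularity conditions involving a size parameter $n$, it proves
$$\mathrm{Corr}^{\le D}(\lambda)^2\le2q'\quad\text{for }\lambda\le\frac1{q'\log n},\qquad q'=q(D\log^2n).\tag{1.1}$$
It also proves a converse that loses a power of $D$, and reads the pair as an approximate low-degree analogue of the I–MMSE relation [GSV05]. In typical models the potential changes slope at $q(D)$ when $\lambda\asymp D/q(D)$. So (1.1) falls short of the predicted SNR by a factor of at least $D\log n$.

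Sharper bounds are known for particular models with independent latent coordinates [SoW25, FS26, FJSW26]. Li [Li26] derives hardness of estimation from mild bounds on $\Lambda_d$ in a range of models, conditionally on the low-degree conjecture. As [FS26] points out, low-degree hardness of estimation does not follow formally from that of detection. The difficulty is that estimators are normalized under the law of $Y$, which in general has no explicit orthogonal polynomials. This leaves the question:

> *Does the overlap alone bound the low-degree MMSE, whatever the prior?*

### 1.1 Contributions

The answer is yes.

**Theorem 1.1 (Informal, see Theorems 2.2, 2.3 and 2.6).** *Fix any prior and any degree $D$, and let $d\asymp D\log^2D$.*

1. *If $\log\Lambda_d(\lambda)\le D$, then at SNR $(1-\epsilon)\lambda$ the squared degree-$D$ correlation is $O_\epsilon\big((1+\log\Lambda_d(\lambda))/\lambda\big)$.*
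2. *If the annealed FP potential increases from $q_0$ up to a high quantile of the overlap, that squared correlation is $O_\epsilon(q_0+1/\lambda)$.*
3. *The reweighted squared correlation of Definition 2.1 is $O(a_d)$ at SNR $D/(2a_d)$, and $\Omega(a_D)$ at SNR $eD/a_D$.*

Compared with [TWZ26], the cumulant assumption disappears, the constants are independent of the dimension, and the powers of $D$ lost in the equivalence become powers of $\log D$. The factor $1-\epsilon$ cannot be replaced by $1+\epsilon$ (Section 3.2).

**Remark 1.2.** The ideal statement would have $d=O_\epsilon(D)$. We do not know whether it holds in general. Proposition 2.5 removes the logarithms when the overlap moments grow at least quadratically.

## 2 Main Result: FP monotonicity and low-degree MMSE for arbitrary priors

The annealed potential at $q(D)$ describes events of probability $e^{-D}$. A two-sided statement needs estimators that are allowed to focus on rare events too.

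**Definition 2.1 (Reweighted correlation).** With $\psi$ scalar and $f$ vector-valued, both nonzero polynomials of degree at most $D$, let
$$\mathrm{Corr}_*^{\le D}(\lambda)=\sup_{\psi,f}\frac{\mathbb E[\psi(Y)\langle f(Y),X\rangle]}{\sqrt{\mathbb E\psi(Y)^2\,\mathbb E|f(Y)|^2}}.$$

The ratio is the correlation of the estimator $f/\psi$ under the law reweighted by $\psi(Y)^2$. Taking $\psi=1$ shows that $\mathrm{Corr}^{\le D}\le\mathrm{Corr}_*^{\le D}$.

### 2.1 Correlation upper bounds from an increasing potential

**Theorem 2.2 (Low-degree I–MMSE inequality).** *For each $\epsilon\in(0,1)$ there is a constant $C_\epsilon$ with the following property. For any prior, any $\lambda>0$, and any integers $D\ge1$ and $d\ge C_\epsilon D\log^2(2D)$ such that $\log\Lambda_d(\lambda)\le D$,*
$$\frac12\int_0^{(1-\epsilon)\lambda}\mathrm{Corr}^{\le D}(s)^2\,ds\le\log\Lambda_d(\lambda)+e^{-D},\tag{2.1}$$
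$$\mathrm{Corr}_*^{\le D}((1-\epsilon)\lambda)^2\le C_\epsilon D/\lambda.\tag{2.2}$$

For unrestricted estimators, half the integral of the squared correlation up to $\lambda$ equals the Kullback–Leibler divergence of $Y$ from pure noise [GSV05]. So (2.1) is the low-degree form of $\mathrm{KL}\le\log(1+\chi^2)$.

**Theorem 2.3 (Increasing FP potential implies hardness).** *Let $\epsilon\in(0,1/3)$ and $q_0\ge0$. Take an integer $D\ge\lambda q_0+\log(2/\epsilon)$, an odd integer $d\ge C_\epsilon D\log^2(2D)$, and $k\ge2d\log(1+\lambda a_{2d})$. If $\mathcal F_{\mathrm{ann},\lambda}$ is nondecreasing on $[q_0,q(k)]$, then*
$$\mathrm{Corr}^{\le D}((1-3\epsilon)\lambda)^2\le\frac2\epsilon\Big(q_0+\frac{\log(6/\epsilon)}\lambda\Big).$$

**Remark 2.4 (Discrete priors).** Monotonicity enters the proof only through
$$\mathbb P\big(q_0+u<A\le q(k)\big)\le e^{-\lambda u}\qquad\text{for all }u\ge0.\tag{2.3}$$
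The theorem therefore holds for any prior satisfying (2.3), with or without a density.

**Proposition 2.5 (No logarithms for heavy overlap tails).** *Let $\kappa\ge2$, and suppose $a_k\le Bk^\kappa$ for $1\le k\le D+1$. Then $\mathrm{Corr}^{\le D}(\lambda)^2\le C_\kappa B$ for all $\lambda\le(D+1)^{1-\kappa}/(60B)$.*

### 2.2 Correlation lower bounds and the equivalence

**Theorem 2.6 (Fixed-point relation).** *There is an absolute constant $C$ such that, for any prior, any even $D\ge2$ and $d=\lceil CD\log^2(2D)\rceil$,*
$$\mathrm{Corr}_*^{\le D}\Big(\frac D{2a_d}\Big)^2\le Ca_d,\qquad\mathrm{Corr}_*^{\le D}\Big(\frac{eD}{a_D}\Big)^2\ge\frac{a_D}{4e}.$$

The next corollary uses the typical overlap behavior described in [TWZ26, Remark 2.6].

**Corollary 2.7 (Equivalence).** *Let $D\ge2$ be even. Suppose $q(k)\asymp Bk^\kappa$ for all $k\ge1$, and $-(\log p)'(q(D))\asymp D/q(D)$. Put $L=\log^{2\kappa}(2D)$. Then*
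$$\mathcal F_{\mathrm{ann},\lambda}'(q(D))\ge0\ \Longrightarrow\ \mathrm{Corr}_*^{\le D}(c\lambda/L)^2\le CL\,q(D),$$
$$\mathcal F_{\mathrm{ann},\lambda}'(q(D))\le0\ \Longrightarrow\ \mathrm{Corr}_*^{\le D}(C\lambda)^2\ge c\,q(D).$$
*The constants $c,C>0$ depend only on $\kappa$ and the implied constants.*

**Remark 2.8 (Comparison with (1.1)).** Suppose $D\le\mathrm{polylog}(n)$, $a_{2d}\le n^{O(1)}$ and $q'\ge n^{-O(1)}$. In polynomial dimension, the last two bounds follow from the regularity conditions of [TWZ26]. For large $n$, Hölder's inequality gives
$$a_d\le q'+a_{2d}e^{-D\log^2n/(2d)}\le2q'.$$
Since $\Lambda_d(\lambda)\le e^{\lambda a_d}$, (2.2) yields $\mathrm{Corr}^{\le D}(D/(4q'))^2\le Cq'$. Up to the constant, this is (1.1) without the cumulant assumption, at an SNR larger by a factor of order $D\log n$.

**Remark 2.9 (Reweighting is needed for the converse).** Let $N=1$ and $X=|G|^\kappa$ with $G$ standard Gaussian. Then $q(k)\asymp k^\kappa$, but $\mathrm{Corr}^{\le D}(\lambda)^2\le\mathbb EX^2=O(1)$ at every SNR. Any converse for the ordinary correlation must thus lose a power of $D$.

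Such a converse does hold. With $S=\mathbb EXX^\top$ we have $\operatorname{tr}S^2=a_2^2$ and $\operatorname{tr}S^3\le a_2^3$. The linear estimator $SY$ then gives
$$\mathrm{Corr}^{\le1}(\lambda)^2\ge\frac{\lambda a_2^2}{1+\lambda a_2}$$
for every prior. Under the quantile assumption of Corollary 2.7 and at $\lambda\asymp1/q(D)$, this recovers the bound $q(D)/D^{2\kappa}$ of [TWZ26, Theorem 2.9].

### 2.3 Proof ideas

Let $Q=N(0,I_N)$, let $\|\cdot\|_p$ be the norm of $L^p(Q)$, and let
$$U_tg(y)=\mathbb E\,g\big(e^{-t/2}y+\sqrt{1-e^{-t}}\,Z\big).$$

Gaussian integration by parts shows that the low-degree correlation depends only on the low-order moments of $Y$. If the degree-$d$ likelihood ratio $\ell$ were nonnegative, it would be a density with those moments and with entropy at most $\log\Lambda_d$. The classical I–MMSE argument, applied to this density, would prove (2.1).

In general $\ell$ takes negative values. It does, however, integrate low-degree squares to nonnegative numbers, and after noise this is enough.

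**Theorem 2.10 (Noise restores positivity).** *For each $\delta\in(0,1]$ there is a constant $C_\delta$ with the following property. Let $H\ge1$, and let $k\ge C_\delta H\log^2(2H)$ be an integer. If a polynomial $\ell$ on $\mathbb R^N$ satisfies $\mathbb E_Q[\ell\psi^2]\ge0$ for every polynomial $\psi$ of degree at most $k$, then its negative part after noise satisfies*
$$\|(U_{2\delta}\ell)_-\|_1\le e^{-H}\|\ell\|_2.$$

The proof is a maximum principle in time. If the negative part decays slowly, some cutoff $\phi$ of the negative region has small Dirichlet energy, so most of its Hermite weight has low degree.

We cannot simply truncate $\phi$, since the error might fall where $\ell$ is exponentially large. Instead, we use the noise to measure the degree. This splits the smoothed $\phi^2$ into an almost exact sum of low-degree squares and some small *nonnegative* pieces. Those pieces feel only the negative part of $\ell$. The measurement has about $\log H$ stages with quadratically growing thresholds, which is the source of the factor $\log^2H$.

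Several ideas here have antecedents. Replacing a distribution by a bounded model that fools given tests is the theme of the dense model theorem [RTTV08]. Approximation of densities by low-degree squares appears in [LRS15]. Other consequences of low-degree bounds under noise are studied in [HKK+26]. The operators in (6.2) below are the Kraus operators of the pure-loss channel of quantum optics.

## 3 Applications

### 3.1 Tensor PCA with dependent priors

**Corollary 3.1.** *Let $X=x^{\otimes r}$ with $r\ge2$. Suppose that, for an independent copy $x'$ of $x$,*
$$(\mathbb E|\langle x,x'\rangle|^j)^{1/j}\le\sigma\sqrt j\qquad(1\le j\le j_0).$$
*Let $d=\lceil C_{1/2}D\log^2(2D)\rceil$. For constants $c_r,C_r>0$ depending only on $r$:*

1. *If $rd\le j_0$ and $\lambda\le c_r\sigma^{-r}d^{1-r/2}$, then $\mathrm{Corr}^{\le D}(\lambda)^2\le C_r\sigma^rd^{r/2-1}$.*
2. *If $r\ge4$, $r(D+1)\le j_0$ and $\lambda\le c_r\sigma^{-r}D^{1-r/2}$, then $\mathrm{Corr}^{\le D}(\lambda)^2\le C_r\sigma^r$.*

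Any $O(1)$-subgaussian vector $x\in\mathbb R^n$ with $|x|\asymp\sqrt n$ qualifies, with $\sigma\asymp\sqrt n$. Its coordinates may be dependent. The low-degree MMSE is then $(1-o(1))\mathbb E|X|^2$ for all $D=o(n/\log^2n)$.

The SNR matches the detection tradeoff $\lambda\asymp n^{-r/2}D^{1-r/2}$ of [KWB19], up to a constant for $r\ne3$ and a factor $\log D$ for $r=3$. Fu and Sohn [FS26] prove this tradeoff for estimation with no logarithmic loss, for i.i.d. coordinates and $D\le n^{\delta}$ with a constant $\delta>0$.

For i.i.d. sparse Rademacher coordinates of density $\rho\gg n^{-1/2}$, Bernstein's inequality allows $\sigma\asymp\rho\sqrt n$ and $j_0=\rho^2n$. This extends the degree range of [TWZ26] from $O(\log n)$ to order $\rho^2n/\log^2n$.

### 3.2 The sharp constant

**Corollary 3.2.** *Let $X=x^{\otimes2}$, where $x\in\mathbb R^n$ has i.i.d. coordinates from a fixed centered subgaussian law of variance one. For fixed $\epsilon\in(0,1)$ there is $c>0$ such that*
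$$\mathrm{Corr}^{\le D}\Big(\frac{1-\epsilon}{2n}\Big)^2=O(n)\qquad\text{for }D\le cn/\log^3n.$$

This threshold is already known [SoW25, FJSW26], and we include it to show that Theorem 2.3 finds it from the overlap alone. At $\lambda=(1+\epsilon)/(2n)$, degree $O(\log n)$ achieves squared correlation $\Omega(n^2)$ [FJSW26]. Hence Theorem 2.2 is false with $1+\epsilon$ in place of $1-\epsilon$.

## 4 Conclusion

In every GAM, a bound $\log\Lambda_d\lesssim d/\log^2d$ rules out good estimators of degree up to order $d/\log^2d$, at essentially the same SNR. Two questions remain.

- **The logarithms.** Does Theorem 2.10 hold with $k=C_\delta H$? This would give $d=O_\epsilon(D)$ throughout.
- **Large likelihood ratios.** When $\log\Lambda_d$ is of order $d$ or more, our bounds say nothing. They do not, for example, recover the exact nontrivial errors computed in [FJSW26].

## 5 Additional notation for the proofs

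We write $\mathbb E_s$ for expectation in the GAM at SNR $s$, and $|\cdot|$ for the Euclidean norm of a vector or tensor. For a multi-index $\alpha$, $|\alpha|$ is the sum of its entries. The orthonormal Hermite polynomials are $h_\alpha$, so $U_th_\alpha=e^{-t|\alpha|/2}h_\alpha$. We abbreviate $U_t\ell$ to $\ell_t$.

The degree-$d$ likelihood ratio at SNR $\lambda$ is
$$\ell=\sum_{|\alpha|\le d}\frac{\lambda^{|\alpha|/2}\,\mathbb EX^\alpha}{\sqrt{\alpha!}}\,h_\alpha.$$
Since $\mathbb Eh_\alpha(v+Z)=v^\alpha/\sqrt{\alpha!}$, it satisfies
$$\|\ell\|_2^2=\Lambda_d(\lambda),\qquad\mathbb E_{\lambda e^{-t}}P(Y)=\mathbb E_Q[\ell_tP]\quad\text{whenever }\deg P\le d.\tag{5.1}$$

## 6 Proof that an increasing potential implies MMSE lower bounds

### 6.1 Gaussian background

We use the following dimension-free facts. See [BGL14] for (G1)–(G3).

**(G1)** A scalar or vector polynomial $f$ of degree at most $k$ satisfies $\|f\|_4\le3^{k/2}\|f\|_2$ and $\|\nabla f\|_2^2\le k\|f\|_2^2$.

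**(G2)** For nonzero $g\ge0$ in $L^2(Q)$, de Bruijn's identity reads
$$\int_0^\infty\mathbb E_Q\frac{|\nabla U_tg|^2}{U_tg}\,dt=2\,\mathbb E_Q\Big[g\log\frac g{\|g\|_1}\Big].$$

**(G3)** A probability density $w$ relative to $Q$ satisfies $|\mathbb E_Q[y\,w(y)]|^2\le2\mathbb E_Q[w\log w]\le2\log\mathbb E_Qw^2$.

**(G4)** Reverse hypercontractivity [Bor82]: if $u,v\ge0$, $t\ge\delta>0$ and $b=1-e^{-\delta/2}$, then $\mathbb E_Q[v\,U_tu]\ge\|u\|_b\|v\|_b$.

**(G5)** Complex hypercontractivity [Wei79]: the operator $T_zh_\alpha=z^{|\alpha|}h_\alpha$ is a contraction of complex $L^4(Q)$ for every $z$ in the lens $\Omega=\{z:|1-z^2|<2(1-|z|^2)\}$.

### 6.2 Key Lemmas

The proofs of these lemmas are in Section 6.6.

**Lemma 6.1.** *Both $\mathrm{Corr}^{\le D}$ and $\mathrm{Corr}_*^{\le D}$ are nondecreasing in the SNR.*

**Lemma 6.2 (Approximation in $L^4$).** *For each $t>0$ there is $\theta=\theta(t)\in(0,1)$ with the following property. For any $\Psi\in L^4(Q;\mathbb R^M)$ and $k\ge0$, some polynomial map $\psi$ of degree at most $k$ satisfies*
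$$\|U_t\Psi-\psi\|_4\le\frac{\theta^{k+1}}{1-\theta}\|\Psi\|_4.$$

**Lemma 6.3 (Splitting a square).** *Let $\delta\in(0,1]$ and $m\ge1$. Put $\omega=2^m/\delta$ and $\tau_i=2^i/\omega$ for $0\le i\le m$. Let $k\ge C'_\delta2^m(m+1)^2$, where $C'_\delta$ is large enough. If $0\le\phi\le1$ and $\nabla\phi\in L^2(Q)$, then*
$$U_\delta(\phi^2)=S+R+\sum_{i=0}^mU_{\delta-\tau_i}g_i,$$
*where $S$ is a sum of squares of polynomials of degree at most $k$, each $g_i$ takes values in $[0,1]$, and*
$$\|R\|_2\le\tfrac13e^{-2^m}\|\phi\|_2,\qquad\|g_0\|_1\le\frac{\|\nabla\phi\|_2^2}{400\,\omega},\qquad\|g_i\|_1\le e^{-8\cdot2^i}\|\phi\|_2^2\quad(i\ge1).$$

We also need a sum-of-squares formula for the noise operator. For each multi-index $\beta$, the Hermite expansion in $z$,
$$\phi\big(e^{-t/2}y+\sqrt{1-e^{-t}}\,z\big)=\sum_\beta K_\beta^t\phi(y)\,h_\beta(z),\tag{6.1}$$
defines an operator $K^t_\beta$. By the Hermite addition formula, $K_\beta^th_\alpha=0$ unless $\beta\le\alpha$, in which case
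$$K_\beta^th_\alpha=\binom\alpha\beta^{1/2}e^{-t|\alpha-\beta|/2}(1-e^{-t})^{|\beta|/2}\,h_{\alpha-\beta}.\tag{6.2}$$
Parseval's identity in $z$ and formula (6.2) give, respectively,
$$\sum_\beta(K_\beta^t\phi)^2=U_t(\phi^2),\qquad K_\beta^t=(1+e^{-t/2})^{|\beta|/2}\,U_{t/2}K_\beta^{t/2}.\tag{6.3}$$
In particular, $U_t$ preserves sums of squares of polynomials of degree at most $k$.

### 6.3 Proof of the positivity theorem

Let $m$ be the least integer with $2^{m-1}\ge H+1$, and take $\omega,\tau_i$ from Lemma 6.3. That lemma applies with our $k$ if $C_\delta$ is large.

**Step 1: A measure of negativity.** Define
$$\Phi(x)=\begin{cases}0,&x\le1,\\(x-1)^2/2,&1\le x\le2,\\x-3/2,&x\ge2,\end{cases}\qquad W(t)=\sup_{a>0}a^2\,\mathbb E_Q\Phi(-\ell_t/a).$$
Checking each interval shows that
$$x-\tfrac32\le\Phi(x)\le\min(|x|,x^2,|x|^3),\qquad\Phi'(x)^2\le2\Phi(x),\qquad\Phi(x)\le x\,\Phi'(x)^2.$$
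If $0\le g\le1$, the first inequality gives $-\mathbb E_Q[\ell_tg]\le W(t)/a+\frac32a\|g\|_1$ for every $a>0$. Optimizing over $a$,
$$-\mathbb E_Q[\ell_tg]\le\sqrt{6W(t)\|g\|_1}.\tag{6.4}$$

We claim that
$$V(t,a):=e^{\omega(t-\delta)_+}a^2\,\mathbb E_Q\Phi(-\ell_t/a)\le\|\ell\|_2^2\qquad(0\le t\le2\delta,\ a>0).\tag{6.5}$$
The claim gives $W(2\delta)\le e^{-2^m}\|\ell\|_2^2$. Applying (6.4) to the indicator of $\{\ell_{2\delta}<0\}$ then proves the theorem, because $\sqrt6\,e^{-2^{m-1}}\le e^{-H}$.

**Step 2: The maximizer.** Suppose that (6.5) fails. The function $V$ is continuous. It tends to zero, uniformly in $t$, as $a\to0$ or $a\to\infty$. It therefore has a maximizer $(t,a)$. Since $\Phi(x)\le x^2$, we must have $t>\delta$. Put
$$x=-\ell_t/a,\qquad M=\mathbb E_Q\Phi(x)>0,\qquad\phi=\Phi'(x).$$
Then $0\le\phi\le1$ and $\|\phi\|_2^2\le2M$. Comparing with earlier times, maximality gives
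$$W(t-\tau_i)\le e^{\omega\tau_i}a^2M=e^{2^i}a^2M.\tag{6.6}$$

Next, $\partial_t\ell_t=\frac12(\Delta-y\cdot\nabla)\ell_t$ and $\nabla\phi=\mathbf 1_{\{1<x<2\}}\nabla x$ almost everywhere. Gaussian integration by parts yields
$$\partial_t\,\mathbb E_Q\Phi(-\ell_t/a)=-\tfrac12\|\nabla\phi\|_2^2.$$
The left derivative of $V$ in $t$ is nonnegative at the maximizer. Hence $\|\nabla\phi\|_2^2\le2\omega M$.

**Step 3: The contradiction.** Apply Lemma 6.3 to $\phi$. We obtain $\|g_0\|_1\le M/200$, and $\|g_i\|_1\le2Me^{-8\cdot2^i}$ for $i\ge1$. Moreover
$$\mathbb E_Q[\ell_{t-\delta}S]=\mathbb E_Q[\ell\,U_{t-\delta}S]\ge0$$
by the hypothesis and (6.3). Using $\Phi(x)\le x\Phi'(x)^2$ and the self-adjointness of $U$, followed by (6.4) and (6.6),
$$\begin{aligned}aM&\le-\mathbb E_Q[\ell_t\phi^2]\le\|\ell\|_2\|R\|_2-\sum_{i=0}^m\mathbb E_Q[\ell_{t-\tau_i}g_i]\\&\le\frac{\sqrt{2M}}3e^{-2^m}\|\ell\|_2+aM\Big(\sqrt{\frac{6e}{200}}+\sqrt{12}\sum_{i\ge1}e^{-7\cdot2^{i-1}}\Big).\end{aligned}$$
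The last bracket is less than $1/2$. Thus $a\sqrt M\le e^{-2^m}\|\ell\|_2$, and $V(t,a)\le e^{2^m}a^2M\le\|\ell\|_2^2$. This contradiction proves (6.5), and with it Theorem 2.10. ∎

### 6.4 Proof of the I–MMSE inequality

Let $\delta=\epsilon/3$, so that $e^{-3\delta}\ge1-\epsilon$. Write $\Lambda=\Lambda_d(\lambda)\le e^D$. Put $H=C_0D$ and $\eta=e^{-H/4}$. The constant $C_0$ is taken large in terms of $\epsilon$, and $C_\epsilon$ is then taken large in terms of $C_0$.

**Step 1: A nonnegative model.** By (5.1), the degree-$d$ likelihood ratio $\ell$ satisfies the hypothesis of Theorem 2.10 with $k=\lfloor d/2\rfloor$. Write $\ell_{2\delta}=g-r$, where $g$ and $r$ are its positive and negative parts. Then
$$\|g\|_2,\|r\|_2\le\sqrt\Lambda,\qquad1\le\|g\|_1=1+\|r\|_1\le1+\eta,\qquad\|r\|_{4/3}\le\sqrt{\|r\|_1\|r\|_2}\le e^{(D-H)/2}.$$

For $t\ge3\delta$, set $s=\lambda e^{-t}$ and $L_t=U_{t-2\delta}g>0$. If $\deg P\le2D+1$, then (5.1), Hölder's inequality and (G1) give
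$$\big|\mathbb E_sP(Y)-\mathbb E_Q[L_tP]\big|=\big|\mathbb E_Q[r\,U_{t-2\delta}P]\big|\le e^{O(D)-H/2}\,\|U_{t-2\delta}P\|_2.\tag{6.7}$$

**Step 2: Comparing norms.** For a scalar or vector polynomial $f$ of degree at most $D$, let $\|f\|_{(t)}^2=\mathbb E_Q[L_t|f|^2]$.

For $u\ge0$ and $b\in(0,1)$, Hölder's inequality implies $\|u\|_b\ge\|u\|_1(\|u\|_1/\|u\|_2)^{2/b}$. Apply this to $g$ and to $|f|^2$, bounding $\||f|^2\|_2$ by (G1). Then (G4) gives
$$\|f\|_{(t)}^2\ge e^{-C_1D}\|f\|_2^2,\qquad C_1=\frac4{1-e^{-\delta/2}}.\tag{6.8}$$
Combining this with (6.7) for $P=|f|^2$, and taking $C_0$ large, we get
$$\mathbb E_s|f(Y)|^2\ge(1-\eta)\|f\|_{(t)}^2.\tag{6.9}$$

**Step 3: Integration by parts.** Let $\psi,f$ be as in Definition 2.1. Put $v=\psi f$ and $P=\langle y,v\rangle-\operatorname{div}v$. Gaussian integration by parts gives
$$\mathbb E_sP(Y)=\sqrt s\,\mathbb E_s\langle v(Y),X\rangle,\qquad\mathbb E_Q[L_tP]=\mathbb E_Q\langle\nabla L_t,v\rangle,\qquad\mathbb E_QP=0.$$
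It also gives $\|P\|_2^2\le\|v\|_2^2+\|\nabla v\|_2^2$. By (G1) and (6.8),
$$\|P\|_2\le e^{O_\epsilon(D)}\|\psi\|_{(t)}\|f\|_{(t)}.$$
Since $P$ has mean zero, $\|U_{t-2\delta}P\|_2\le e^{\delta-t/2}\|P\|_2$. For large $C_0$, (6.7) and Cauchy–Schwarz now yield
$$\sqrt s\,\mathbb E_s[\psi(Y)\langle f(Y),X\rangle]\le\|f\|_{(t)}\bigg(\Big(\mathbb E_Q\frac{\psi^2|\nabla L_t|^2}{L_t}\Big)^{1/2}+\eta e^{-t/2}\|\psi\|_{(t)}\bigg).\tag{6.10}$$

**Step 4: Proof of (2.1).** Take $\psi=1$ and let $I_t=\mathbb E_Q[|\nabla L_t|^2/L_t]$. By (6.9) and (6.10),
$$\sqrt{(1-\eta)s}\;\mathrm{Corr}^{\le D}(s)\le\sqrt{I_t}+2\eta e^{-t/2}.$$
By (G2) and Jensen's inequality,
$$\int_{3\delta}^\infty I_t\,dt\le2\|g\|_1\log\frac{\|g\|_2^2}{\|g\|_1^2}\le2(1+\eta)\log\Lambda.$$
Since $ds=-s\,dt$, Minkowski's inequality gives
$$\int_0^{\lambda e^{-3\delta}}\mathrm{Corr}^{\le D}(s)^2\,ds\le\frac{\big(\sqrt{2(1+\eta)\log\Lambda}+2\eta\big)^2}{1-\eta}\le2\log\Lambda+2e^{-D}.$$
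The last step uses $\log\Lambda\le D$ and $\eta=e^{-C_0D/4}$.

**Step 5: Proof of (2.2).** Take $t=3\delta$ and write $L=L_t=U_\delta g$. For fixed $y$, the function
$$w(z)=\frac{g\big(e^{-\delta/2}y+\sqrt{1-e^{-\delta}}\,z\big)}{L(y)}$$
is a probability density relative to $Q$. Its mean is $\sqrt{e^\delta-1}\,\nabla\log L(y)$. By (G3),
$$|\nabla\log L|^2\le\frac4\delta\log\frac{\sqrt{U_\delta(g^2)}}L.$$
Average this against the probability density $\psi^2L/\|\psi\|_{(t)}^2$. Jensen's inequality, Cauchy–Schwarz, (G1) and (6.8) give
$$\frac{\mathbb E_Q[\psi^2|\nabla L|^2/L]}{\|\psi\|_{(t)}^2}\le\frac4\delta\log\frac{\|\psi\|_4^2\,\|g\|_2}{\|\psi\|_{(t)}^2}=O_\epsilon(D).$$
Insert this into (6.10), and apply (6.9) to both $\psi$ and $f$. We obtain $\lambda\,\mathrm{Corr}_*^{\le D}(\lambda e^{-3\delta})^2=O_\epsilon(D)$. Lemma 6.1 completes the proof of Theorem 2.2. ∎

### 6.5 Proofs of Theorem 2.3 and Proposition 2.5

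*Proof of Theorem 2.3.* The hypothesis says that $p(q)e^{\lambda q}$ is nonincreasing on $[q_0,q(k)]$. Thus $p(q)\le e^{-\lambda u}p(q-u)$ for $q\in[q_0+u,q(k)]$. Integrating gives (2.3).

Put $\lambda'=(1-\epsilon)\lambda$. By (2.3), $(A-q_0)_+\mathbf 1_{\{A\le q(k)\}}$ is stochastically dominated by an exponential variable of rate $\lambda$. Therefore
$$\mathbb E\big[e^{\lambda'A};\,A\le q(k)\big]\le e^{\lambda q_0}/\epsilon.$$
As in [BEH+22], we use that for odd $d$ the sum $\sum_{j\le d}u^j/j!$ is at most $e^u$ for every real $u$. It is also at most $(1+|u|)^d$. Applying Cauchy–Schwarz on the event $\{A>q(k)\}$,
$$\Lambda_d(\lambda')\le\frac{e^{\lambda q_0}}\epsilon+e^{-k/2}(1+\lambda a_{2d})^d\le\frac2\epsilon e^{\lambda q_0}\le e^D.$$
Now apply (2.1) at $\lambda'$. The range of integration contains $[(1-3\epsilon)\lambda,(1-2\epsilon)\lambda]$, so Lemma 6.1 gives the stated bound. ∎

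*Proof of Proposition 2.5.* Let $\mathsf M_k$ and $\mathsf C_k$ be the $k$-th moment and cumulant tensors of $X$. The cumulant bound of [SW22, Theorem 2.2], summed over the coordinates of $X$, states that
$$\mathrm{Corr}^{\le D}(\lambda)^2\le\sum_{k=1}^{D+1}\frac{\lambda^{k-1}|\mathsf C_k|^2}{(k-1)!}.$$
Expanding the logarithm of the formal moment generating series gives
$$\frac{\mathsf C_k}{k!}=\sum_{l\ge1}\frac{(-1)^{l-1}}l\sum_{\substack{j_1+\dots+j_l=k\\j_i\ge1}}\operatorname{Sym}\bigotimes_{i=1}^l\frac{\mathsf M_{j_i}}{j_i!}.$$
There are fewer than $2^k$ terms, and symmetrization does not increase the norm. Since $|\mathsf M_j|^2=\mathbb EA^j$ and $\kappa\ge2$,
$$\frac{|\mathsf M_j|}{j!}\le(e^2Bk^{\kappa-2})^{j/2}\qquad(j\le k).$$
Consequently $|\mathsf C_k|^2/(k-1)!\le k(4e^2Bk^{\kappa-1})^k$. The assumption on $\lambda$ gives $4e^2\lambda Bk^{\kappa-1}\le1/2$. The sum is therefore at most $4e^2B\sum_{k\ge1}k^\kappa2^{1-k}$. ∎

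### 6.6 Proofs of Key Lemmas

*Proof of Lemma 6.1.* For $s'<s$, an observation at SNR $s'$ can be generated as $\sqrt{s'/s}\,Y+\sqrt{1-s'/s}\,Z'$. Here $Y$ has SNR $s$ and $Z'$ is fresh noise. Conditionally on $Z'$, the functions $\psi$ and $f$ are polynomials of degree at most $D$ in $Y$. Apply the definition at SNR $s$, and average over $Z'$ using Cauchy–Schwarz. ∎

*Proof of Lemma 6.2.* This is the complex-analytic method used for heat smoothing in [MN14, EI20].

First, (G5) extends to vector-valued functions. To see this, apply it to $\langle G,\Psi\rangle$ for a standard complex Gaussian vector $G$, and average using $\mathbb E|\langle G,v\rangle|^4=2|v|^4$.

The lens $\Omega$ is convex and symmetric about the real axis. It contains $(-1,1)$ and lies in the unit disc. Let $\zeta$ be the conformal map from the unit disc onto $\Omega$ with $\zeta(0)=0$ and $\zeta'(0)>0$. It has real Taylor coefficients, and $\zeta(\theta)=e^{-t/2}$ for some $\theta\in(0,1)$.

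Expand the holomorphic $L^2$-valued function $T_{\zeta(w)}\Psi$ as $\sum_jw^j\Psi_j$. Because $\zeta(w)^n$ vanishes to order $n$ at zero, $\Psi_j$ is a real polynomial of degree at most $j$. Cauchy's formula and (G5) give $\|\Psi_j\|_4\le\|\Psi\|_4$. Take $\psi=\sum_{j\le k}\theta^j\Psi_j$. ∎

*Proof of Lemma 6.3.* Set $\tau_{-1}=0$ and
$$\Delta_i=\tau_i-\tau_{i-1},\qquad p_i=e^{-\tau_{i-1}}-e^{-\tau_i},\qquad\nu_i=400\,\omega(i+1)^2.$$
Since $\tau_m=\delta\le1$, we have $\tau_i/6\le p_i\le\tau_i$.

**The decomposition.** For a word $w=(\beta_0,\dots,\beta_i)$ of multi-indices, let
$$\phi_w=K_{\beta_i}^{\Delta_i}\cdots K_{\beta_0}^{\Delta_0}\phi.$$
Say that $w$ is *accepted* if $|\beta_j|\le p_j\nu_j$ for all $j\le i$. Say that it is *rejected* if this holds for all $j<i$ and fails for $j=i$. Among words of length $i+1$, let $G_i$ be the sum of $\phi_w^2$ over the accepted ones and $g_i$ the sum over the rejected ones. Put $G_{-1}=\phi^2$.

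By (6.3), $U_{\Delta_i}G_{i-1}=G_i+g_i$. Hence $G_i+g_i\le U_{\tau_i}(\phi^2)\le1$, and
$$U_\delta(\phi^2)=G_m+\sum_{i=0}^mU_{\delta-\tau_i}g_i.$$

**The rejected pieces.** Consider $n$ particles with independent exponential lifetimes of mean one. Let $J_j$ be the number that die in $(\tau_{j-1},\tau_j]$, so that $J_j\sim\mathrm{Bin}(n,p_j)$. Let $r_i(n)$ be the probability that $i$ is the first index with $J_i>p_i\nu_i$.

Write $\phi=\sum_\alpha\hat\phi_\alpha h_\alpha$. Each product of the operators (6.2) sends distinct Hermite polynomials to orthogonal functions. Its squared coefficients are the probabilities of the corresponding death histories, starting from $\alpha_l$ particles of each type $l$. Therefore
$$\|g_i\|_1=\sum_\alpha\hat\phi_\alpha^2\,r_i(|\alpha|).$$

Markov's inequality gives $r_0(n)\le n/\nu_0$. This proves the bound on $g_0$, since $\sum_\alpha|\alpha|\hat\phi_\alpha^2=\|\nabla\phi\|_2^2$.

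For $i\ge1$ we use a Chernoff bound. If $J$ is binomial with mean $\mu$, then $\mathbb Ez^J\le e^{\mu(z-1)}$. Choose $z=\sqrt{u/\mu}$ and use $\log z\ge1-1/z$. This bounds $\mathbb P(J\ge u)$ for $u\ge\mu$, and $\mathbb P(J\le u)$ for $u\le\mu$, by $\exp(-(\sqrt u-\sqrt\mu)^2)$.

Rejection at stage $i$ requires both $J_i>p_i\nu_i$ and $J_{i-1}\le p_{i-1}\nu_{i-1}$. Since $\sqrt{\nu_i}-\sqrt{\nu_{i-1}}=20\sqrt\omega$, either
$$\sqrt n\le\sqrt{\nu_i}-10\sqrt\omega\qquad\text{or}\qquad\sqrt n\ge\sqrt{\nu_{i-1}}+10\sqrt\omega.$$
Bound the first event in the first case and the second event in the second. For every $n$ we obtain
$$r_i(n)\le\exp\big(-100\,\omega\min(p_{i-1},p_i)\big)\le e^{-100\,\omega\tau_i/12}\le e^{-8\cdot2^i}.$$

**The accepted piece.** Let $\Psi$ be the finite vector $(\phi_w)$ indexed by the accepted words of length $m+1$. Then $|\Psi|^2=G_m$, so $\|\Psi\|_4^2\le\|\phi^2\|_2\le\|\phi\|_2$.

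Each of these words has $|\beta_m|\le J:=400\cdot2^m(m+1)^2$, and $\Delta_m=\delta/2$. By the two identities in (6.3), we can write $\Psi=U_{\delta/4}\Psi'$ with
$$|\Psi'|^2\le2^J\,U_{\delta/4}G_{m-1}\le2^J\,U_{3\delta/4}(\phi^2).$$
Thus $\|\Psi'\|_4^2\le2^J\|\phi\|_2$. Lemma 6.2 provides $\psi$ of degree at most $k$ with
$$\|\Psi-\psi\|_4\le\xi\|\phi\|_2^{1/2},\qquad\xi=\frac{2^{J/2}\theta^{k+1}}{1-\theta},\qquad\theta=\theta(\delta/4).$$
For large $C'_\delta$ we have $\xi\le e^{-2^m}/9$. Set $S=|\psi|^2$ and $R=|\Psi|^2-|\psi|^2$. Then
$$\|R\|_2\le\|\Psi-\psi\|_4\,\|\Psi+\psi\|_4\le3\xi\|\phi\|_2,$$
as required. ∎

## 7 Proof that a decreasing potential implies correlation lower bounds

**Lemma 7.1.** *For every prior, $\log\Lambda_D(\lambda)\le2\sqrt{\lambda D}\;\mathrm{Corr}_*^{\le D}(\lambda)$.*

*Proof.* Let $\psi$ be the degree-$D$ likelihood ratio at SNR $\lambda$, and put $G(u)=\mathbb E\psi(uX+Z)^2$. By (5.1),
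$$G(0)=\Lambda_D(\lambda),\qquad G(\sqrt\lambda)\ge(\mathbb E_\lambda\psi)^2=\Lambda_D(\lambda)^2.$$
Applying (G1) conditionally on $X$ gives $\mathbb E|\nabla\psi(uX+Z)|^2\le DG(u)$. For $0\le u\le\sqrt\lambda$, Definition 2.1 with $f=\nabla\psi$ and Lemma 6.1 then give
$$G'(u)=2\,\mathbb E_{u^2}[\psi\langle\nabla\psi,X\rangle]\le2\sqrt D\;\mathrm{Corr}_*^{\le D}(\lambda)\,G(u).$$
Integrate $G'/G$ from $0$ to $\sqrt\lambda$. ∎

*Proof of Theorem 2.6.* At $\lambda=D/a_d$ we have $\Lambda_d(\lambda)\le e^{\lambda a_d}=e^D$. The upper bound is then (2.2) with $\epsilon=1/2$.

At $\lambda=eD/a_D$, with $D$ even, we have $\Lambda_D(\lambda)\ge(\lambda a_D)^D/D!\ge e^D$. Lemma 7.1 gives $\mathrm{Corr}_*^{\le D}(\lambda)^2\ge D/(4\lambda)=a_D/(4e)$. ∎

*Proof of Corollary 2.7.* We have $a_k\ge q(k)/e$ and $a_k^k=\int_0^\infty q(t)^ke^{-t}\,dt$. The quantile assumption therefore gives $a_k\asymp Bk^\kappa$. Hence $a_D\asymp q(D)$ and $a_d\asymp Lq(D)$.

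Also $\mathcal F'_{\mathrm{ann},\lambda}(q(D))=-(\log p)'(q(D))-\lambda$. A nonnegative slope thus implies $\lambda\lesssim D/q(D)$, and a nonpositive slope implies $\lambda\gtrsim D/q(D)$. Apply Theorem 2.6 and Lemma 6.1. ∎

## 8 Proofs for applications

*Proof of Corollary 3.1.* Since $A=\langle x,x'\rangle^r$, we have $a_k\le(r\sigma^2k)^{r/2}$ whenever $rk\le j_0$. Part 2 is Proposition 2.5 with $\kappa=r/2$.

For part 1, set $\lambda_0=(2e)^{-1}(r\sigma^2)^{-r/2}d^{1-r/2}$. Then
$$\Lambda_d(\lambda_0)\le1+\sum_{k=1}^d(e\lambda_0a_k/k)^k\le2.$$
By (2.1) with $\epsilon=1/2$ and Lemma 6.1, $\mathrm{Corr}^{\le D}(\lambda_0/4)^2\le12/\lambda_0$. ∎

*Proof of Corollary 3.2.* Bernstein's inequality gives
$$\mathbb P(|\langle x,x'\rangle|>u)\le2\exp\Big(-\frac{u^2}{2n+Cu}\Big).$$
Put $\lambda=(1-\epsilon/2)/(2n)$. For a small constant $c_1>0$, it follows that $\mathbb P(A>q)\le2e^{-\lambda q}$ for $0\le q\le c_1n^2$. So (2.3) holds with $q_0=(\log2)/\lambda$ and $k=c_2n$, for a small constant $c_2>0$.

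The same inequality gives $a_{2d}=O(n^2)$ for $d\le n$. The conditions of Theorem 2.3, with $\epsilon/6$ in place of $\epsilon$, can therefore be met at $D=\lfloor cn/\log^3n\rfloor$ for large $n$. That theorem and Lemma 6.1 give the bound, which extends to smaller degrees by inclusion. ∎
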